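\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amscd}
\title[Sufficiently regular covering spaces in dimension four]
{Sufficiently regular covering spaces of closed hyperbolic 4-manifolds
which cannot be compactified}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bd}{\partial}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\begin{abstract}
We show that every closed hyperbolic 4-manifold commensurable with a compact
right-angled polytope has a covering space which is homotopy equivalent to a
finite graph, has infinitely many covering translations, and is not the
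interior of a compact manifold. Thus Simon's conjecture fails in dimension
four even for free subgroups, and even under the regularity hypothesis used by
Myers in dimension three. The example is an infinite cyclic covering of a
convex cocompact hyperbolic 4-manifold.
\end{abstract}

\maketitle

\section{Introduction}

A manifold is \textit{almost compact} if it can be obtained from a compact
manifold by deleting a closed subset of the boundary. An open manifold is
therefore almost compact exactly when it is the interior of a compact one.
Simon \cite{Si} conjectured that a covering space of a compact
$\mathbf{P}^2$-irreducible 3-manifold is almost compact whenever its
fundamental group is finitely generated. Myers \cite{My} proved this for
non-cyclic subgroups of infinite index in their normalizers, that is, for
coverings with infinitely many covering translations. The full conjecture is
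now known. It follows from geometrization and the tameness theorem of Agol
\cite{Ag tame} and Calegari and Gabai \cite{Ca-Ga}, by an argument of Long and
Reid (see \cite{Ca}).

In dimension four there are two known ways for such a statement to fail.
Davis \cite{Da} constructed closed aspherical manifolds whose universal
coverings are not almost compact; these manifolds are not hyperbolic. Kapovich
and Potyagailo \cite{Ka-Po} found finitely generated discrete subgroups of
$\Isom(\HH^4)$ which are not finitely presented, and Bowditch and Mess
\cite{Bo-Me} found such subgroups in cocompact lattices; the corresponding
manifolds do not have the homotopy type of a finite complex. One is left with
the question whether a covering space of a closed hyperbolic 4-manifold is
almost compact when its homotopy type allows it to be. This paper shows that
the answer is no, even when the homotopy type is that of a graph and the
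covering is regular enough for Myers' theorem.

Throughout the paper $P$ is a compact right-angled polytope in $\HH^4$, for
example the right-angled 120-cell, and $W$ is the group generated by the
reflections in its facets. We let $M$ be a closed hyperbolic 4-manifold such
that $\pi_1(M)\cap W$ has finite index in both $\pi_1(M)$ and $W$. Any
torsion-free subgroup of finite index in $W$ gives such an $M$.

\begin{thm}\label{main}
There is a finitely generated free subgroup $H$ of $\pi_1(M)$ whose covering
space $p:\Mt\rightarrow M$ has the following properties.
\begin{enumerate}
\item The group of covering translations is infinite. More precisely, $p$
factors as
\[ \begin{CD} \Mt @>q>> M^* @>r>> M, \end{CD} \]
where $q$ is an infinite cyclic covering and $M^*$ is convex cocompact, hence
almost compact.
\item $\Mt$ is not almost compact.
\end{enumerate}
\end{thm}

We deduce this from the following result. For a discrete group $F$ of
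isometries of $\HH^4$ we write $\Lambda(F)$ for its limit set and $\Omega(F)$
for its domain of discontinuity in $S^3=\bd\HH^4$.

\begin{thm}\label{embed}
Let $F$ be a non-cyclic, convex cocompact, free subgroup of $\pi_1(M)\cap W$.
Then there are subgroups $F\leq H\leq G\leq\pi_1(M)$ such that $G$ is convex
cocompact, $H$ is finitely generated, free, and normal in $G$, and
$G/H\cong\Z$. If $\Omega(F)$ is not simply connected, then they can be chosen
so that $\HH^4/H$ is not almost compact.
\end{thm}

In section 2 we find a subgroup $F$ for which $\Omega(F)$ is not simply
connected. The proof of Theorem \ref{embed} occupies the remaining sections.
In section 3 we thread an $F$-invariant tree of reflection groups through
$\Omega(F)$. In section 4 we show that each of these groups is virtually
free-by-cyclic, and we match up their fibrations to obtain $G$ and $H$. The
covering translations then move the convex core of $F$ to infinitely many
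places in $\HH^4/H$. In section 5 we show that each of these copies makes its
own contribution to the fundamental group at infinity.

Kleinian groups in $S^3$ with wild Cantor limit sets go back to Bestvina and
Cooper \cite{Be-Co}, following work of Freedman and Skora \cite{Fr-Sk}, and
examples without parabolic elements are due to Matsumoto \cite{Mat}; see
\cite[\S7]{Ka}. We include a construction of the convex cocompact example
which we need, and use a theorem of Bowen \cite{Bw} to move it into the
lattice. Chains of spheres were used to prescribe the topology of limit sets
in \cite{Ap-Te} and \cite{GLT}. Fibering of right-angled Coxeter groups was
studied in \cite{JNW} and their $\ell^2$-homology in \cite{Da-Ok}. Our
fibrations come from Kielak's extension \cite{Ki} of Agol's criterion
\cite{Ag fiber}. The argument uses the right-angled tessellation in an
essential way, so it does not cover all closed hyperbolic 4-manifolds, and it
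gives no estimate for the rank of $H$.

Taking a closed neighborhood of the convex core of $M^*$, we see that the
Stallings fibration theorem \cite{St}, on which Myers' proof rests, has no
analogue for convex hyperbolic 4-manifolds.

\begin{cor}
There are a compact hyperbolic 4-manifold $N$ with convex boundary and an
epimorphism $\pi_1(N)\rightarrow\Z$ with finitely generated free kernel such
that the associated infinite cyclic covering space of $N$ is not almost
compact. In particular the epimorphism is not induced by a fibration of $N$
over $S^1$.
\end{cor}

\section{A wild free subgroup}

We use the following case of Maskit's combination theorem
\cite[VII.C.2]{Ma}, which is proved in higher dimensions in \cite{LOW}. Let
$G_1$ and $G_2$ be non-elementary, torsion-free, convex cocompact groups with a
common infinite cyclic subgroup $Z$. Suppose that $S^3$ is the union of two
$Z$-invariant closed 3-balls $B_1$, $B_2$ meeting along their common boundary,
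that $B_i\cap\Lambda(G_i)=\Lambda(Z)\subset\bd B_i$, and that
$gB_i\cap B_i=\emptyset$ for all $g\in G_i-Z$. Then
$\Gamma=\langle G_1,G_2\rangle$ is convex cocompact and isomorphic to
$G_1*_ZG_2$, and $\Omega(\Gamma)/\Gamma$ is obtained by gluing the two
manifolds $(\Omega(G_i)-G_i\cdot\inte B_i)/G_i$ along
$(\bd B_1-\Lambda(Z))/Z$.

\begin{lem}\label{wild}
There is a non-cyclic, convex cocompact, free subgroup $\Gamma$ of
$\Isom^+(\HH^4)$ such that $\Omega(\Gamma)$ is not simply connected.
\end{lem}

\begin{proof}
Let $\Pi$ be a hyperbolic plane in $\HH^4$. Following normal rays to infinity
identifies $\Pi\times S^1$ with $S^3-\bd\Pi$, where $S^1=\R/2\pi\Z$. An
isometry of $\Pi$ together with a rotation of $S^1$ determines an isometry of
$\HH^4$.

Choose half-planes $D(a^{-1})$, $D(a)$, $D(b)$, $D(b^{-1})$ in $\Pi$ with
disjoint closures, in this cyclic order, and let $\Delta$ be the closed region
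between them. For $g=a,b$, let $g$ act on $\Pi$ by an orientation preserving
isometry which carries the exterior of $D(g^{-1})$ onto the interior of
$D(g)$, and on $S^1$ by rotation through $-2\pi/5$. The closure $\beta(g)$ of
$D(g)\times S^1$ is a round ball, and $V=\langle a,b\rangle$ is the Schottky
group defined by the four balls. Let $B$ be the complement of their interiors.
Then $\Omega(V)/V$ is obtained from $B$ by identifying boundary spheres in
pairs. Let $S$ be the union of the two resulting spheres.

Put $c=aabab$. Since $c=a(ab)^2$, the elements $c$ and $ab$ form a basis of
$V$. Since $c$ has five letters, it acts trivially on $S^1$, and so it is a
pure translation of $\HH^4$ along a line $\ell\subset\Pi$. Let
$\alpha=\ell\times\{0\}$, and let $g_i$ be the initial subword of $c$ of
length $i$. The translates of $\alpha$ which meet $B$ are the $g_i^{-1}\alpha$,
$1\leq i\leq5$. The arc $e_i=B\cap g_i^{-1}\alpha$ is a chord of $\Delta$ placed
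at height $2\pi i/5$. The heights are distinct, so $\alpha$ projects to a knot
$k$ in $\Omega(V)/V$. Reading off consecutive letters of $c$, we find that
\begin{itemize}
\item $e_1$ joins $\beta(a^{-1})$ to $\beta(a)$,
\item $e_2$ and $e_4$ join $\beta(a^{-1})$ to $\beta(b)$,
\item $e_3$ and $e_5$ join $\beta(b^{-1})$ to $\beta(a)$.
\end{itemize}
Regard the balls and arcs as the vertices and edges of a graph. Close up
$e_2\cup e_4$ and $e_3\cup e_5$ inside the balls to get disjoint circles
$\zeta$ and $\zeta'$. Their linking number does not depend on how this is
done. Move $e_2$ to $e_4$ through chords joining the same two sides of
$\Delta$, while the height increases from $4\pi/5$ to $8\pi/5$. The rectangle
swept out misses $e_5$. By the cyclic order of the half-planes, it crosses
$e_3$ once. Hence the linking number is $\pm1$.

We claim that no 2-sphere in $\Omega(V)/V$ meets $k$ transversely in a single
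point. The argument is a spatial form of Whitehead's cut vertex lemma. Suppose
there is such a sphere, and choose one, $\Sigma$, which meets $S$ transversely
in the least number of circles, all disjoint from $k$. If there are no circles,
then $\Sigma\subset B$ crosses a separating edge of the graph. This edge must be
$e_1$, and then $\Sigma$ separates $\zeta$ from $\zeta'$, which is impossible.
Otherwise $\Sigma$ has two innermost disks, and one of them, $D$, misses $k$.
It is properly embedded in $B$, with its boundary on one of the four balls,
say $\beta$. Complete $D$ to a sphere $\Sigma'$ by a disk in $\beta$. If the
other three balls lie on one side of $\Sigma'$, then so do all five arcs. In
that case $D$ cuts off from $B$ a 3-ball missing $k$, and an isotopy across it
reduces the number of circles. Thus $\beta$ is a cut vertex of the graph, so it
is $\beta(a)$ or $\beta(a^{-1})$. But then $\zeta$ and $\zeta'$ can be closed
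up on opposite sides of $\Sigma'$, which is again impossible. This proves the
claim.

Rays normal to $\ell$ identify $S^3-\bd\ell$ with $S^2\times\R$ in such a way
that $c$ acts only on the second factor and $\alpha=\{n\}\times\R$. Let $B_1$
be the closure of $D_\epsilon\times\R$, where $D_\epsilon$ is the disk of
radius $\epsilon$ about $n$, and let $B_2$ be the closure of $S^3-B_1$. For
small $\epsilon$, $D_\epsilon\times\R$ projects to a tubular neighborhood of
$k$, and $B_1$ satisfies the hypotheses of the combination theorem for
$(V,\langle c\rangle)$. Let $E$ be the exterior of this neighborhood. The torus
$\bd E$ is incompressible in $E$. Indeed, the boundary of a compressing disk
has trivial image in $V$ and so is a meridian, and this is ruled out by the
claim.

Choose $w$ with $\tanh w>\cos\epsilon$. There is a compact orientable
hyperbolic surface $R$ whose boundary is a single geodesic, of length equal to
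the translation length of $c$, with an embedded collar of width $w$. To see
this, take a closed surface with a simple closed geodesic of that length. By
\cite{Sc}, pass to a finite covering in which it lifts and has a collar of
width $w$ on each side. Cut along the lift, keep one component, and cap off
the second boundary curve, if there is one, with a one-holed torus.

Let $\Pi'$ be the plane through $\ell$ in the direction $n$. Let
$J=\pi_1(R)$ act on $\Pi'$, and trivially on its normal circle, so that the
universal covering of $R$ lies on the side of $\ell$ toward $n$ and $c$ is the
boundary element belonging to $\ell$. In the coordinates $\Pi'\times S^1$, the
ball $B_2$ is the closure of $\{d\leq w_0\}\times S^1$, where $d$ is the signed
distance from $\ell$ and $\tanh w_0=\cos\epsilon$. Since $w>w_0$, it satisfies
the hypotheses for $(J,\langle c\rangle)$.

Hence $\Gamma=V*_{\langle c\rangle}J\cong\Z*J$ is convex cocompact and free,
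and $\Omega(\Gamma)/\Gamma$ is the union of $E$ and a copy of $R\times S^1$
along an incompressible torus. Its fundamental group contains $\Z\oplus\Z$, so
is not $\Gamma$. Thus $\Omega(\Gamma)$ is not simply connected.
\end{proof}

\begin{lem}\label{lattice}
The group $\pi_1(M)\cap W$ has a non-cyclic, convex cocompact, free subgroup
$F$ such that $\Omega(F)$ is not simply connected.
\end{lem}

\begin{proof}
Fix a basis for the group $\Gamma$ of Lemma \ref{wild} and a left invariant
metric on $\Isom^+(\HH^4)$. By Bowen's theorem \cite[Theorem 1.1]{Bw}, for each
$\epsilon>0$ there are a function $j:\Gamma\rightarrow\Isom^+(\HH^4)$ and a
subgroup $\Gamma'$ of finite index in $\Gamma$ such that
\begin{itemize}
\item $j(gs)$ is within $\epsilon$ of $j(g)s$ whenever $g\in\Gamma$ and
$s^{\pm1}$ is a basis element,
\item $j(g'g)=j(g')j(g)$ for $g'\in\Gamma'$ and $g\in\Gamma$,
\item $F=j(\Gamma')$ lies in $\pi_1(M)\cap W$.
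\end{itemize}

Smoothing a neighborhood of the convex hull of $\Lambda(\Gamma)$ (see
\cite{Pa-Pa}) gives a $\Gamma$-cocompact convex set $N$ whose boundary is
smooth and has positive definite second fundamental form. Normal rays identify
$\bd N$ with $\Omega(\Gamma)$. Choose a smooth compactly supported function
$\lambda\geq0$ on $\HH^4$ whose $\Gamma$-translates have positive sum on $N$.
In the hyperboloid model, let $\Psi(x)$ be the unit multiple of
\[ \sum_{g\in\Gamma}\lambda(g^{-1}x)\,j(g)g^{-1}x . \]
Then $\Psi(g'x)=j(g')\Psi(x)$ for $g'\in\Gamma'$. For any $g_0\in\Gamma$, the
point $j(g_0)^{-1}\Psi(g_0x)$ is the unit multiple of
\[ \sum_{g\in\Gamma}\lambda(g^{-1}x)\,[\,j(g_0)^{-1}j(g_0g)g^{-1}]\,x . \]
For $x$ in a fixed compact set only finitely many $g$ contribute, and the
brackets tend to the identity as $\epsilon\rightarrow0$, uniformly in $g_0$.
So for small $\epsilon$ the map $\Psi$ is everywhere on $N$ as $C^2$-close to
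an isometry as we like. The pulled back metric then makes $N$ a complete,
simply connected hyperbolic manifold with locally convex boundary. Its
developing map $\Psi$ is therefore an embedding onto a closed convex set
\cite[\S1.4]{CEG}. It follows that $F\cong\Gamma'$, that $F$ is convex
cocompact, and that $\Omega(F)\cong\bd\Psi(N)\cong\Omega(\Gamma)$.
\end{proof}

Thus Theorem \ref{main} follows from Theorem \ref{embed}, with $M^*=\HH^4/G$.

\section{A tree of reflection groups}

From now on $F$ is as in Theorem \ref{embed}. Let $C$ be the convex hull of
$\Lambda(F)$ in $\HH^4$, let $\Omega=\Omega(F)$, and let $Y=\Omega/F$. Since
$\Lambda(F)$ is a Cantor set, $Y$ is a closed connected 3-manifold and
$\pi_1(Y)\rightarrow F$ is onto. Rays normal to $C$ define an equivariant
retraction
\[ \rho:(\HH^4-C)\cup\Omega\rightarrow\Omega, \]
and $x\mapsto(\rho(x),d(x,C))$ is a homeomorphism from $\HH^4-C$ to
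$\Omega\times(0,\infty)$.

Fix a smooth loop $\gamma$ in $\Omega$, and take it to be essential if $\Omega$
is not simply connected. Choose a finite graph $\Theta\subset Y$, with no loops
and with valences at most three, such that $\pi_1(\Theta)\rightarrow F$ is an
isomorphism. By general position we may assume that $\Theta$ misses the image
of $\gamma$. Its preimage $X\subset\Omega$ is a tree. Let $U$ be the preimage
of an open regular neighborhood of $\Theta$, so small that $U$ misses $\gamma$.
Then $U$ is contractible.

A \textit{wall} is the fixed hyperplane of a reflection in $W$; we use the same
letter for the wall and the reflection. Two distinct walls either cross at
right angles or have disjoint closures. If a wall $u$ is at positive distance
from $C$, let $h_u$ be the closed half-space in $\HH^4\cup S^3$ which it cuts
off from $C$. This is a compact subset of $\HH^4\cup\Omega$. We measure the
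\textit{size} of $h_u$ in a metric lifted from the compact manifold
$(\HH^4\cup\Omega)/F$. The size tends to zero as $d(u,C)\rightarrow\infty$.

A set $\B$ of walls at positive distance from $C$ is \textit{admissible} if it
consists of finitely many $F$-orbits and any two of its members either cross or
have disjoint half-spaces. For $R$ greater than the distance from $C$ to each
wall of $\B$, let $Q(\B,R)$ be what remains of $\HH^4$ after we remove the
interior of $h_u$ for all $u\in\B$ and all $u$ with $d(u,C)\geq R$. It is an
$F$-invariant, convex, right-angled polyhedron. The walls of its facets are the
vertices of its \textit{nerve} $K$, and a set of them spans a simplex if the
facets have a common point. We call the vertices in $\B$ \textit{large} and the
others \textit{small}.

\begin{lem}\label{poly}
The polyhedron $Q=Q(\B,R)$ has the following properties.
\begin{enumerate}
\item $Q/F$ is compact, the vertices of $K$ form an admissible set containing
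$\B$, and the interiors of their half-spaces cover $\Omega$.
\item Two vertices are adjacent if and only if their half-spaces meet. The
complex $K$ is flag and has no induced 4-cycle. The link of each vertex is a
2-sphere.
\item Let $R$ be sufficiently large. If $z$ and $z'$ are small vertices which
are equal or adjacent, and $u$ and $u'$ are large vertices adjacent to $z$ and
$z'$ respectively, then $u$ and $u'$ are equal or adjacent.
\end{enumerate}
\end{lem}

\begin{proof}
Since $P$ is compact, there are $D,\theta>0$ such that every geodesic segment
of length $D$ crosses some wall at an angle of at least $\theta$. Applying this
to a ray, we see that each point of $\Omega$ is interior to half-spaces $h_u$
with $d(u,C)$ arbitrarily large. Hence $Q$ is closed in $\HH^4\cup\Omega$, and
$Q/F$ is compact. A ray from $C$ to a point of $\Omega$ must then leave $Q$
through a facet, so the interiors of the half-spaces of the facets cover
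$\Omega$.

Let $u\in\B$, and let $x$ be a point of $u$ nearest to $C$. It lies in no
$h_{u'}$ with $d(u',C)\geq R$, and in no $h_{u'}$ with $u'\in\B$ disjoint from
$u$. If $u'\in\B$ crosses $u$, then $x$ is not interior to $h_{u'}$, since its
reflection in $u'$ would be nearer to $C$. Nor is it on $u'$, since $u'$ would
then contain the perpendicular from $x$ to $C$. So $u$ supports a facet. The
half-spaces of two disjoint walls are either disjoint or nested, and they
cannot be nested if both walls support facets. This proves (1).

The reflections in the facets of $Q$ generate the right-angled Coxeter group
with nerve $K$, and $Q$ is a strict fundamental domain for it (see
\cite{Da book}). In particular, facets whose walls cross pairwise have a common
point. An induced 4-cycle would give a subgroup $\Z\oplus\Z$ of $W$. Each facet
is compact, since it lies within a bounded distance of $C$ and the closure of
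its wall misses $\Lambda(F)$. Thus each facet is a simple 3-polytope, and (2)
follows.

Disjoint half-spaces of $\B$ are a definite distance apart, while the sizes of
the small half-spaces tend to zero as $R\rightarrow\infty$. This gives (3).
\end{proof}

\begin{lem}\label{tree}
There are a polyhedron $Q=Q(\B,R)$ with nerve $K$, and finite full subcomplexes
$L_v$ of $K$ indexed by the vertices $v$ of $X$, such that $L_{gv}=gL_v$ for
$g\in F$ and the following hold.
\begin{enumerate}
\item $L_v$ is obtained from a full subcomplex $S_v$ of $K$, homeomorphic to
$S^2$, by deleting a vertex of valence five and adjoining a vertex $y_v$. The
link of $y_v$ in $L_v$ is the disjoint union of an edge and a vertex.
\item The union $L$ of the $L_v$ is a full subcomplex. If $v$ and $w$ are
joined by an edge $e$ of $X$, then $L_v\cap L_w$ consists of two non-adjacent
vertices $a_e$, $a'_e$. Otherwise $L_v\cap L_w=\emptyset$ for $v\neq w$.
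\item $\rho(h_u)\subset U$ for each vertex $u$ of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Lemma \ref{poly} three times, at successively finer scales. All
choices are made $F$-equivariantly. At each stage we take $R$ so large that the
new half-spaces which we use lie in the open set $\rho^{-1}(U)$. This will
ensure (3).

First consider $Q(\emptyset,R)$. For each vertex $v$ of $X$ choose a vertex
$s_v$ of the nerve with $v\in h_{s_v}$, and a vertex $s'_v$ adjacent to it. The
link of the edge $s_vs'_v$ is a cycle of length at least five. Choose
non-adjacent vertices $b_v$, $y_v$ in it. For large $R$ the four half-spaces
meet $S^3$ inside a small round ball in $U$ about $v$, and these balls are
disjoint. In suitable M\"obius coordinates the complement in $S^3$ of the four
half-spaces is
\[ \{x\in\R^3 \,|\, x_1>0,\ x_2>0,\ 1<|x|<\mu\}, \]
where the two concentric spheres bound the walls $b_v$ and $y_v$. Let $\B_0$
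consist of all the walls $s_v,s'_v,b_v,y_v$. The complement in $U$ of their
half-spaces is connected. By general position we can therefore choose an
$F$-invariant family of disjoint arcs in $U$ consisting of
\begin{itemize}
\item one arc from $h_{b_v}$ to $h_{y_v}$ for each vertex $v$, and
\item two arcs from $h_{b_v}$ to $h_{b_w}$ for each edge $vw$ of $X$.
\end{itemize}
We require that each arc meet the half-spaces of $\B_0$ only in its endpoints,
and that each endpoint lie in only one of them.

Next consider $Q(\B_0,R)$ with a larger $R$. Let $\alpha$ be one of the arcs,
running from $h_u$ to $h_{u'}$. By Lemma \ref{poly}(1) it is covered by the
interiors of small half-spaces. Hence the nerve contains a path
$u,z_1,\ldots,z_m,u'$ in which each $z_i$ is small and $h_{z_i}$ meets $\alpha$.
Choose a shortest such path. It is an induced path. For large $R$ we have
$m\geq3$, and no $z_i$ is equal or adjacent to any other wall of $\B_0$ or to a
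small vertex of the path chosen for another arc. Let $\B$ consist of $\B_0$ and
the vertices of all these paths. It is admissible, by Lemma \ref{poly}(1).

On the path from $b_v$ to $y_v$ mark the neighbor $s''_v$ of $y_v$. On the two
paths belonging to an edge $e$ of $X$ mark vertices $a_e$ and $a'_e$, one on
each path, not adjacent to its ends. Let $T_v$ be the tree consisting of $b_v$
and the parts of the paths leaving $b_v$ which come before the marked vertices.
Distinct trees $T_v$ are disjoint and are not joined by an edge. The walls of
$\B-T_v$ adjacent to $T_v$ are $s_v$, $s'_v$, $s''_v$, and the $a_e$, $a'_e$ for
the edges $e$ at $v$. There are at most nine of them, and each has exactly one
neighbor in $T_v$. The only adjacent pair among them is $s_v$, $s'_v$.

Finally let $Q=Q(\B,R)$, where $R$ is so large that Lemma \ref{poly}(3) holds.
Let $S_v$ be the full subcomplex of $K$ spanned by the vertices outside $T_v$
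which are adjacent to $T_v$. We show that it is a 2-sphere.

For a vertex $x$ of $S_v$ let $\sigma(x)$ be the set of its neighbors in $T_v$.
By Lemma \ref{poly}(3) and the previous paragraph, $\sigma(x)$ is a vertex or an
edge of $T_v$. Let $x,x'\in S_v$ be adjacent, and let $u\in\sigma(x)$ and
$u'\in\sigma(x')$. Then $u$ and $u'$ are equal or adjacent. If $x$ and $x'$ are
both small, this is Lemma \ref{poly}(3). If $x$ is large and $x'$ is small,
that lemma shows that $x$ is adjacent to $u'$, so $u=u'$. If both are large,
then $u=u'=b_v$. It follows that $\sigma(x)$ meets $\sigma(x')$, for otherwise
$x,u,u',x'$ would be an induced 4-cycle. Subtrees which meet pairwise have a
common vertex, so each simplex of $S_v$ lies in the link of some $u\in T_v$.

Let $S(u)$ be the link of $u\in T_v$ with the open stars of the vertices of
$T_v$ removed. The corresponding closed stars are disjoint disks, because each
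$\sigma(x)$ is a vertex or an edge. Thus $S(u)$ is a sphere with one hole for
each neighbor of $u$ in $T_v$. If $u$ and $u'$ are adjacent, then $S(u)$ and
$S(u')$ meet in the boundary circle which is the link of $uu'$. Otherwise they
are disjoint. Hence $S_v=\bigcup S(u)$ is a connected sum of 2-spheres.

Since $S_v$ is flag and has no induced 4-cycle, its vertices have valence at
least five. By Euler's formula at least twelve of them have valence exactly
five, so one of these is small. Delete it and adjoin $y_v$ to get the full
subcomplex $L_v$. By Lemma \ref{poly}(3) no small vertex of $S_v$ is adjacent to
$y_v$. Thus the link of $y_v$ in $L_v$ consists of the edge $s_vs'_v$ and the
vertex $s''_v$. This proves (1).

Let $v\neq w$. By Lemma \ref{poly}(3), a small vertex of $S_v$ is neither equal
nor adjacent to a small vertex of $S_w$, and each large vertex adjacent to it
lies in $T_v$ or in $S_v$. The only edges between large vertices of $L$ are
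those among $s_v,s'_v,s''_v,y_v$ for a single $v$. This proves (2).
\end{proof}

\section{The infinite cyclic covering}

Let $W_L$ and $W_v$ be the subgroups of $W$ generated by the vertices of $L$ and
of $L_v$. For an edge $e$ of $X$ let $D_e$ be the infinite dihedral group
$\langle a_e,a'_e\rangle$, and let $c_e=a_ea'_e$. By Lemma \ref{tree}(2), $W_L$
is the amalgam of the groups $W_v$ along the groups $D_e$, in the pattern of the
tree $X$. We refer to \cite{Lu} for $\ell^2$-Betti numbers.

\begin{lem}\label{acyclic}
The group $W_v$ has virtual cohomological dimension at most two, and all of its
$\ell^2$-Betti numbers vanish.
\end{lem}

\begin{proof}
Put $y=y_v$. Let $A$ be generated by the vertices of $L_v$ other than $y$, and
let $B\cong(\Z_2\times\Z_2)*\Z_2$ be generated by the link of $y$. Then
\[ W_v=A*_B(B\times\langle y\rangle). \]
By Andreev's theorem \cite{An}, the Coxeter group with nerve $S_v$ is the
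reflection group of a compact right-angled polyhedron in $\HH^3$. So $A$ is a
Kleinian group acting on $\HH^3$ with non-empty domain of discontinuity. Since
$B$ is virtually free, the statement about dimension follows.

The group with nerve $S_v$ has Euler characteristic zero. It is the amalgam of
$A$ and $A_0\times\Z_2$ along $A_0$, where $A_0$ is the right-angled pentagon
group and $\chi(A_0)=-1/4$. Hence $\chi(A)=-1/8$. As $\chi(B)=-1/4$, we get
$\chi(W_v)=0$. It therefore suffices to prove that $b_1^{(2)}(W_v)=0$.

By \cite{Lo-Lu} we have $b_1^{(2)}(A)=-\chi(A)=1/8$. Right-angled Coxeter groups
satisfy the strong Atiyah conjecture \cite{LOS}, and the orders of the finite
subgroups of $W_v$ divide 8. Thus $b_1^{(2)}(W_v)\in\frac18\Z$. Suppose that it
is not zero.

Let $\mathcal{H}=\ell^2(W_v)$. The groups $W_v$, $A$, and $B$ are finitely
generated and non-amenable, so their coboundaries with values in $\mathcal{H}$
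form closed subspaces of their cocycles. The restriction
\[ H^1(W_v;\mathcal{H})\rightarrow H^1(A;\mathcal{H}) \]
is injective. Indeed, if a cocycle $z$ vanishes on $A$, then $z(y)$ is fixed by
the infinite group $B$ and so is zero. The target has von Neumann dimension
$1/8$, and the source has dimension at least $1/8$. So the image is dense.

Since $y$ centralizes $B$, each cocycle $z$ on $W_v$ has the property that
$y\cdot z|_B$ is cohomologous to $z|_B$. This is a closed condition, so it holds
for every cocycle $z:A\rightarrow\mathcal{H}$. Apply it to a cocycle with values
in $\ell^2(A)\subset\mathcal{H}$. Then $y\cdot z$ has values in $\ell^2(yA)$.
The orthogonal projection onto $\ell^2(A)$ commutes with $B$ and kills
$\ell^2(yA)$. We conclude that every cocycle $A\rightarrow\ell^2(A)$ restricts
to a coboundary on $B$.

We contradict this using the ball model of $\HH^3$, with center $o$. Let $f$ be
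a linear function which is not constant on the limit set of $B$, and define
$\hat f(g)=f(g^{-1}o)$ for $g\in A$. For fixed $a\in A$,
\[ |(a\hat f-\hat f)(g)|=|f(g^{-1}ao)-f(g^{-1}o)|
   \leq \mathrm{const}\cdot e^{-d(o,go)}. \]
The series $\sum_{g\in A}e^{-2d(o,go)}$ converges because $A$ has non-empty
domain of discontinuity in $S^2$. So $a\mapsto a\hat f-\hat f$ is a cocycle with
values in $\ell^2(A)$. If it were a coboundary on $B$, then $\hat f|_B$ would be
the sum of a constant and an $\ell^2$ function, and $f$ would be constant on the
limit set of $B$.
\end{proof}

We will use the following consequence of Kielak's theorem. Suppose that $G^0$ is
a torsion-free RFRS group of type $FP$ and cohomological dimension at most two
whose $\ell^2$-Betti numbers vanish. Then there are a subgroup $G'$ of finite
index in $G^0$ and an open set $\mathcal{U}\subset H^1(G';\R)$ such that
\begin{enumerate}
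\item[(a)] the closure of $\mathcal{U}$ contains $H^1(G^0;\R)$, and
\item[(b)] each non-zero rational class in $\mathcal{U}$ has finitely generated
free kernel.
\end{enumerate}
To see this, apply \cite[Theorem 5.2]{Ki}. It gives $G'$ and an open set
$\mathcal{U}=-\mathcal{U}$ satisfying (a), on which the rational Novikov
homology of $G'$ vanishes in degrees at most two. By the higher form of
Sikorav's theorem \cite[\S5]{Fi} and \cite{Bi-Re}, the kernel $N$ of a non-zero
rational class in $\mathcal{U}$ has type $FP_2$ over $\Q$, hence type $FP$ over
$\Q$. Fel'dman's theorem \cite[Theorem 5.5]{Bi} gives
$\cd_\Q N=\cd_\Q G'-1\leq1$. Being torsion-free, $N$ is free \cite{Du}.

\begin{lem}\label{fiber}
The group $F$ normalizes $W_L$ and meets it trivially. There are subgroups
$F\leq H\leq G\leq\pi_1(M)\cap(W_L\rtimes F)$ such that $G$ is convex cocompact,
$H$ is finitely generated, free, and normal in $G$, and $G/H\cong\Z$.
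\end{lem}

\begin{proof}
The first statement holds because $F$ preserves both $L$ and $Q$, while no
non-trivial element of $W_L$ preserves $Q$. Again all choices below are made
$F$-equivariantly.

Let $E(v)$ be the set of edges of $X$ at $v$. For $e\in E(v)$, killing all
generators except $a_e$ and $a'_e$ retracts $W_v$ onto $D_e$. On the commutator
subgroup of $W_v$ this gives a homomorphism $\psi_e$ to
$\langle c_e\rangle\cong\Z$. Whenever they are defined, $\psi_e(c_e^k)=k$ and
$\psi_e(c_f^k)=0$ for $f\neq e$.

Right-angled Coxeter groups are virtually RFRS \cite[Theorem 2.2]{Ag fiber}. So
$W_v$ has a torsion-free RFRS subgroup $G^0_v$ of finite index which lies both
in its commutator subgroup and in $\pi_1(M)$. By Lemma \ref{acyclic} we obtain
$G'_v$ and $\mathcal{U}_v$ satisfying (a) and (b). We have
$G'_v\cap D_e=\langle c_e^{k(v,e)}\rangle$ for some $k(v,e)>0$. Consider the
linear map
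\[ H^1(G'_v;\R)\rightarrow\R^{E(v)},\qquad
   \psi\mapsto\bigl(\psi(c_e^{k(v,e)})/k(v,e)\bigr)_e . \]
The classes $\psi_e$ show that it maps the subspace $H^1(G^0_v;\R)$ onto
$\R^{E(v)}$. By (a), the image $\mathcal{O}_v$ of $\mathcal{U}_v$ is therefore
open and dense.

The graph $\Theta$ has no loops, so $E(v)$ injects into the set $E$ of its
edges. The preimage of $\mathcal{O}_v$ in $\R^E$ is thus open and dense, and it
depends only on the $F$-orbit of $v$. Choose a rational point $(x_e)$, with no
zero coordinate, which lies in all of these finitely many sets. For each $v$
there is a rational class $\varphi_v\in\mathcal{U}_v$ mapping to
$(x_e)_{e\in E(v)}$. By (b) its kernel is finitely generated and free.

Let $n$ be a common multiple of the $k(v,e)$, and put
\[ G_v=\{g\in G'_v \,|\, \psi_e(g)\equiv0 \bmod n \text{ for all } e\in E(v)\}. \]
Then $G_v$ has finite index in $W_v$, and $G_v\cap D_e=\langle c_e^n\rangle$ for
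all $e\in E(v)$. By the normal form theorem \cite{Se}, the $G_v$ generate the
amalgam of the $G_v$ along the $\langle c_e^n\rangle$. This amalgam is
normalized by $F$. Let $G$ be its product with $F$. Then $G\leq\pi_1(M)$, and
$G$ is the fundamental group of a graph of groups over $\Theta$ with vertex
groups $G_v$ and edge groups $\langle c_e^n\rangle$.

If $e$ joins $v$ to $w$, then $\varphi_v(c_e^n)=nx_e=\varphi_w(c_e^n)$. Hence
there is a homomorphism $\varphi:G\rightarrow\Q$ which restricts to $\varphi_v$
on each $G_v$ and vanishes on $F$. Its image is infinite cyclic. Let $H$ be its
kernel. Since $\varphi$ is injective on each edge group, $H$ acts on the
Bass--Serre tree of $G$ with trivial edge stabilizers and with finitely many
orbits of edges. Its vertex stabilizers are conjugate to subgroups of finite
index in the groups $\ker\varphi_v$. So $H$ is finitely generated and free.

It remains to show that $G$ is convex cocompact. The union of the
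$W_L$-translates of $Q$ is convex, because the other facets of $Q$ meet those
in $L$ at right angles. So $\widehat{G}=W_L\rtimes F$ is convex cocompact. It
splits over $\Theta$ with vertex groups $W_v$ and edge groups $D_e$, and the
Bass--Serre tree of $G$ is a subtree of that of $\widehat{G}$. Consider the
union of the vertex cosets in $\widehat{G}$ which belong to this subtree. A
geodesic which leaves it near an edge coset must return near the same coset.
The edge groups are two-ended and hence quasiconvex, so the union is
quasiconvex. The group $G$ acts cocompactly on it, since $G_v$ has finite index
in $W_v$. Thus $G$ is quasiconvex in $\widehat{G}$, and so is convex cocompact.
\end{proof}

\section{The fundamental group at infinity}

The next lemma completes the proof of Theorem \ref{embed}, and with it that of
Theorem \ref{main}.

\begin{lem}\label{end}
If $\gamma$ is essential in $\Omega$, then $\Mt=\HH^4/H$ is not almost compact.
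\end{lem}

\begin{proof}
Let $Q_L$ be the complement in $\HH^4$ of the interiors of the $h_u$, $u\in L$.
It is a convex, $F$-invariant, strict fundamental domain for $W_L$, and it
contains $C$ in its interior. Since $F\leq H\leq W_L\rtimes F$, we have
$H=(H\cap W_L)\rtimes F$. Let $C_0$ be the image of $C$ in $\Mt$. It is compact,
and its preimage $HC$ is the union of the sets $wC$, $w\in H\cap W_L$.

We first construct a map $f_0:\Mt-C_0\rightarrow Y$. By Lemma \ref{tree}(3),
$\rho(\bd Q_L)\subset U$. As $U$ is contractible and $F$ acts freely on $Q_L$,
the restriction of $\rho$ to $\bd Q_L$ extends to an $F$-equivariant map
$\sigma:Q_L\rightarrow U$. Define $\widetilde{f}:\HH^4-HC\rightarrow\Omega$ by
setting, for $w\in W_L$ and $x\in Q_L$,
\[ \widetilde{f}(wx)=\begin{cases}\rho(x) & \text{if } w\in H,\\
   \sigma(x) & \text{if } w\notin H.\end{cases} \]
Distinct translates of $Q_L$ meet only along their boundaries, where the two
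formulas agree. So $\widetilde{f}$ is well defined and continuous. It is
invariant under $H\cap W_L$ and equivariant under $F$. Hence it induces a map
$f_0:\Mt-C_0\rightarrow Y$.

Let $t\in G$ project to a generator of $G/H$, and let $\tau$ be the covering
translation of $\Mt$ which it induces. For $k\in\Z$ put
\[ C_k=\tau^kC_0,\qquad f_k=f_0\circ\tau^{-k}:\Mt-C_k\rightarrow Y. \]

For $s>0$ let $\gamma_s$ be the loop in $\HH^4$ at distance $s$ from $C$ which
$\rho$ maps to $\gamma$. Let $\delta_s$ be its image in $\Mt$. Since $\gamma$
misses $U$, Lemma \ref{tree}(3) shows that $\gamma_s$ lies in $Q_L$. The loops
$\delta_s$ have the following three properties.
\begin{enumerate}
\item \textit{They leave every compact subset of $\Mt$ as
$s\rightarrow\infty$.} The folding map $\HH^4\rightarrow Q_L$ does not increase
distances, fixes $\gamma_s$, and carries each $wC$ to $C$. So $\delta_s$ is at
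distance $s$ from $C_0$.
\item \textit{$f_0(\delta_s)$ is essential in $Y$.} It is the image of $\gamma$
under the covering map $\Omega\rightarrow Y$.
\item \textit{$\delta_s$ is null-homotopic in $\Mt-C_k$ for all $k\neq0$.} The
coset $t^kH$ does not meet $F$. So the preimage $t^kHC$ of $C_k$ is a union of
sets $wC$ with $1\neq w\in W_L$, and it misses $Q_L$. The loop $\gamma_s$
contracts in the convex set $Q_L$.
\end{enumerate}

The group $\pi_1(Y)$ is residually finite, by \cite{He} and geometrization.
Choose a homomorphism $\theta$ from it to a finite group $\Phi$ which does not
kill the class of $\gamma$.

Now suppose that $\Mt$ is the interior of a compact manifold $N$. Then $\Mt$ has
a closed neighborhood of infinity $\bd N\times[0,\infty)$. Let $Z$ be a
component of $\bd N$. For each $k$ the set $Z\times[m,\infty)$ misses $C_k$ when
$m$ is large. The maps $f_k$ and $\theta$ then give a homomorphism
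$\pi_1(Z)\rightarrow\Phi$, whose kernel $N_k(Z)$ does not depend on $m$. There
are finitely many components $Z$, and each $\pi_1(Z)$ is finitely generated, so
it has only finitely many homomorphisms to $\Phi$. Hence there are $k\neq l$
such that $N_k(Z)=N_l(Z)$ for all $Z$.

Choose $m$ so that $\bd N\times[m,\infty)$ misses $C_k\cup C_l$. By (1), for
large $s$ the loop $\tau^k\delta_s$ lies in $Z\times[m,\infty)$ for some $Z$. By
(2) and the choice of $\theta$, its conjugacy class is not in $N_k(Z)$. By (3)
it is null-homotopic in $\Mt-C_l$, so its conjugacy class is in $N_l(Z)$. This
is a contradiction.
\end{proof}

\end{document}
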